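\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\E{\mathbb E}
\def\P{\mathbb P}\def\U{\mathbb U}\def\M{\mathbb M}
\def\A{\mathcal A}\def\B{\mathcal B}\def\del{\partial}\def\eps{\varepsilon}
\def\Hil{\mathsf H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The Large-$N$ Limit of Yang--Mills Theory\\ on Closed Surfaces in Operator Norm}
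\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $\U_N$ Yang--Mills field on a closed surface other than the projective plane converges strongly as $N\to\infty$, for every positive area: operator norms, as well as traces, of all polynomials in the holonomies converge in probability to those of the master field. In particular, no holonomy has outlying eigenvalues. On the sphere, this is the strong convergence of the Brownian loop in $\U_N$, which we obtain below, at, and above the Douglas--Kazakov transition. We construct the limiting $C^*$-algebras, and show that the limit loop is contractible below the transition and is not contractible above it. The main tools are Hamilton's matrix Harnack inequality and a gluing theorem, which shows that strong convergence survives the identification of two boundary circles.
\end{abstract}

\tableofcontents

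\section{Introduction}

Brownian motion on the unitary group $\U_N$ converges, as $N\to\infty$, to Biane's free unitary Brownian motion \cite{Biane}. Driver, Hall and Kemp \cite{DHK}, and independently C\'ebron \cite{Cebron}, described this limit through the action of the heat operator on trace polynomials, and so found the large-$N$ limit of the Segal--Bargmann transform. The two-parameter transform of \cite{DHK} comes from Yang--Mills theory on a cylinder \cite{DH}, and the same heat kernel builds the Yang--Mills measure on every surface. The large-$N$ limit of that measure is the {\em master field}, which Singer \cite{Singer} proposed to understand as a connection with values in an operator algebra.

On the plane, holonomies are words in independent matrices with heat kernel distributions, and they converge to the master field in the sense of operator norms \cite{CDK}. On a closed surface, the holonomies are tied together by a relation, and the available limit theorems \cite{DN,DL2,Dahlqvist} concern normalized traces. These cannot detect a vanishing fraction of the eigenvalues, so they determine neither norms nor spectra. In this paper, we prove convergence of the norms.

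\subsection{Main Definitions and Theorems}

\begin{notation}
On the matrix algebra $\M_N$, $\|\cdot\|$ is the operator norm and $\tr=\frac1N\Tr$. As in \cite{DHK}, the Lie algebra $\mathfrak u_N$ carries the norm $\|X\|_{\mathfrak u_N}^2=N\Tr(XX^*)$. We write $\rho_t$ for the density, relative to Haar probability measure, of the heat kernel of $\frac12\Delta_{\U_N}$. An event holds {\bf with high probability} if its probability tends to $1$ as $N\to\infty$. Limits of random variables are limits in probability.
\end{notation}

\begin{definition}
Let $x$ be a tuple generating a unital $C^*$-algebra with a faithful tracial state $\tau$. Random tuples $X^N$ in $\U_N$ {\bf converge strongly} to $x$ if, for every noncommutative $*$-polynomial $P$,
\[ \tr P(X^N)\to\tau(P(x))\qquad\text{and}\qquad \|P(X^N)\|\to\|P(x)\|. \]
A process converges strongly if its finite-dimensional marginals do.
\end{definition}

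Since $\tau$ is faithful, convergence of traces already implies $\|P(X^N)\|\ge\|P(x)\|-o(1)$. Only the upper bound on norms requires a separate proof.

Let $\Sigma$ be a closed connected surface of area $T>0$ and Euler characteristic $\chi$. Fix a graph on $\Sigma$ whose faces are discs of areas $t_1,\dots,t_n>0$, and a base vertex. For a suitable choice of generators, the Yang--Mills holonomy of each based loop in the graph is a fixed word in the following random matrices; cf.\ \cite[Section 2.4]{LevyMHF}.

\begin{definition}\label{d.YM}
If $\Sigma$ is the sphere, the generators are the values at times $t_1+\dots+t_i$ of the {\bf Brownian loop} $(U_t)_{0\le t\le T}$, the Brownian bridge in $\U_N$ from $I$ to $I$.

If $\chi\le0$, the generators are $A,B,F_1,\dots,F_{-\chi},H_1,\dots,H_n$, subject to
\begin{equation}\label{e.relation} ABA^{-1}B^{-\iota}K(F)=H_1\cdots H_n. \end{equation}
Here $\iota=1$ and $K(F)=[F_1,F_2][F_3,F_4]\cdots$ if $\Sigma$ is orientable, while $\iota=-1$ and $K(F)=F_1^2F_2^2\cdots$ otherwise. With $H_1$ determined by (\ref{e.relation}), the other generators have density $Z_N^{-1}\prod_i\rho_{t_i}(H_i)$ relative to Haar measure.
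\end{definition}

\begin{theorem}\label{t.main}
Let $\Sigma$ be a closed connected surface other than the projective plane, of any area $T>0$. The $\U_N$ Yang--Mills holonomies of any finite family of based loops in a graph on $\Sigma$ converge strongly as $N\to\infty$.
\end{theorem}

By continuous functional calculus, the spectrum of each holonomy, and of each self-adjoint polynomial in the holonomies, converges in Hausdorff distance to the support of its limiting spectral measure. Theorem \ref{t.main} is the combination of Theorems \ref{t.sphere} and \ref{t.genus} below, which also identify the limit. For the sphere, we start from the known one-time marginals. Points of the unit circle are identified with angles $\theta\in(-\pi,\pi]$.

\begin{theorem}[Dahlqvist--Norris \cite{DN}; see also \cite{DK,LM,LW}]\label{t.DN}
For $0<t<T$, the empirical spectral measure of the Brownian loop at time $t$ converges to a symmetric measure $\mu_t$. If $T\le\pi^2$, then $\mu_t$ is the semicircle law of variance $t(T-t)/T$. If $T>\pi^2$, then for $n\ne0$,
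\begin{equation}\label{e.an}
\int e^{in\theta}\,\mu_t(d\theta)=a_n(t)+a_{-n}(t),\qquad a_n(t)=\frac1{n\pi}\int_\alpha^\beta e^{n(T/2-t)x}\sin(n\pi\sigma(x))\,dx.
\end{equation}
Here $0<\alpha<\beta$, and the Douglas--Kazakov density $\sigma$ is an even continuous probability density, equal to $1$ on $[-\alpha,\alpha]$ and to $0$ off $[-\beta,\beta]$. Its Cauchy transform $G(z)=\int\frac{\sigma(x)\,dx}{z-x}$ is continuous up to $\R$ from either side, and $\Re G(x)=Tx/2$ on $[\alpha,\beta]$.
\end{theorem}

Set $T^\circ=T$ if $T<\pi^2$, and $T^\circ=T/2$ otherwise. For $0\le t<T^\circ$, define
\begin{equation}\label{e.phi}
\varphi_t(\theta)=\begin{cases}\displaystyle-\frac{\theta}{T-t}+\int\Big(\frac1{\theta-\theta'}-\frac12\cot\frac{\theta-\theta'}2\Big)\mu_t(d\theta'),&T\le\pi^2,\\[2ex]
\displaystyle-2\sum_{n\ge1}a_{-n}(t)\sin n\theta,&T>\pi^2.\end{cases}
\end{equation}

\begin{theorem}\label{t.sphere}
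For every $T>0$, the Brownian loop converges strongly to a norm-continuous loop of unitaries $(u_t)_{0\le t\le T}$. For $t<T^\circ$ we have $u_t=y_tb_t$, where $b$ is a free unitary Brownian motion and
\begin{equation}\label{e.ODE} \dot y_t=i\varphi_t(y_tb_t)\,y_t,\qquad y_0=1. \end{equation}
If $T\ge\pi^2$, the $C^*$-algebra of the loop is the reduced free product of $C^*(u_t:t\le T/2)$ and its time reversal, amalgamated over $C^*(u_{T/2})$.
\end{theorem}

The proof is completed on page \pageref{proof.sphere}. The two descriptions reflect a topological difference between the phases.

\begin{corollary}\label{c.topology}
In the group of invertible elements of $C^*(u_t:0\le t\le T)$, the loop $t\mapsto u_t$ is contractible if $T<\pi^2$, and is not contractible if $T>\pi^2$.
\end{corollary}

To state the result for $\chi\le0$, let $c_\pm$ be identically distributed unitaries in $(\A,\tau)$, with trace-preserving conditional expectations $E_\pm\colon\A\to C^*(c_\pm)$. Given $a$ with $ac_-a^*=c_+$, put $a_+=a$ and $a_-=a^*$. A {\bf reduced word} is a product
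\begin{equation}\label{e.reduced}
y_0a_{\epsilon_1}y_1\cdots a_{\epsilon_k}y_k,\qquad k\ge1,\quad y_i\in\A,\quad E_{\epsilon_{i+1}}(y_i)=0\text{ whenever }\epsilon_{i+1}=-\epsilon_i.
\end{equation}
The {\bf reduced HNN extension} \cite{Ueda} is generated by $\A$ and such a unitary $a$. It is characterized by having a faithful trace that extends $\tau$ and vanishes on reduced words.

\begin{theorem}\label{t.genus}
Suppose $\chi\le0$. Let $\A$ be generated by freely independent unitaries $b,f_i,h_i$, where $b$ and the $f_i$ are Haar unitaries, and $h_i$ has the law of free unitary Brownian motion at time $t_i$. Then $(B,F,H,A)$ converges strongly to $(b,f,h,a)$ in the reduced HNN extension of $\A$ with $c_-=b$ and $c_+=h_1\cdots h_nK(f)^{-1}b^{\iota}$.
\end{theorem}

The proof of Theorem \ref{t.genus} is on page \pageref{proof.genus}.

\subsection{The Gluing Theorem}

Both theorems are proved by removing an annulus of small area $h$ from the surface and then restoring it. Call a random quantity $\Theta$, depending on $h$ and $N$, {\bf negligible} if $\lim_{h\to0}\limsup_{N}\P(|\Theta|>\eps)=0$ for every $\eps>0$.

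\begin{definition}\label{d.datum}
A {\bf gluing datum} consists, for all small $h>0$ and all $N$, of:
\begin{itemize}
\item random tuples $X_+,X_-$ in $\U_N$, and fixed words $C_\pm$ in $X_\pm$, such that $(C_+,C_-)$ has a density;
\item a matrix $A\in\U_N$ whose density, given $X_\pm$, is proportional to $\rho_h(C_+^{-1}AC_-A^{-1})$;
\item a process $(U_r)_{0\le r\le h}$ which, given $X_\pm$ and $A$, is a Brownian bridge from $C_+$ to $AC_-A^{-1}$.
\end{itemize}
In the {\bf nonseparating case}, $X_+=X_-$ and the glued tuple is $(X_+,A)$. In the {\bf separating case}, the glued tuple is $(X_+,AX_-A^{-1})$.
\end{definition}

The eigenvalues $\lambda_j(r)$ of $U_r$ almost surely never collide; we label them continuously.

\begin{theorem}[Gluing]\label{t.glue}
Suppose that a gluing datum satisfies the following conditions.
\begin{itemize}
\item[(G1)] There are tuples $x_\pm$, generating $C^*$-algebras $\A_\pm$ with faithful traces, such that $\tr P(X_\pm)-\tau(P(x_\pm))$ and $\|P(X_\pm)\|-\|P(x_\pm)\|$ are negligible for all $P$.
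\item[(G2)] $\sup_r\|U_r-C_+\|$ is negligible.
\item[(G3)] For each small $h$ and each $L>0$, there is $m$ such that, with high probability, the labels split into $m$ blocks of size at least $N/2m$, within which $|\lambda_j(r)-\lambda_l(r)|^2\le1/(Lm)$ for all $r$.
\item[(G4)] For each $P$ and each sign, there is a continuous function $f_\pm$ such that the diagonal entries of $P(X_\pm)-f_\pm(C_\pm)$, in an eigenbasis of $C_\pm$, have the form $e_j+e_j'$, where $\max_j|e_j|$ is negligible and $\frac1N\sum_j|e'_j|\to0$ for each fixed $h$.
\end{itemize}
Let $c_\pm\in\A_\pm$ be the limits of $C_\pm$. Then traces and norms of polynomials in the glued tuple differ negligibly from their values in the reduced HNN extension (nonseparating case), or in the reduced free product of $\A_+$ and $\A_-$ amalgamated over $c_+=c_-$ (separating case).
\end{theorem}

The proof is on page \pageref{proof.glue}. Its idea is that, even in a thin annulus, eigenvectors with nearby eigenvalues rotate into one another very quickly. We split off an independent part of this rotation. It almost commutes with $C_+$, yet it is random enough to put the two sides of the annulus in free position over $C_+$.

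\subsection{History and Discussion}

The master field on the plane was constructed by L\'evy \cite{LevyMF} and by Anshelevich and Sengupta \cite{AS}. Driver, Gabriel, Hall and Kemp \cite{DGHK} proved the Makeenko--Migdal equation on compact surfaces, and Hall \cite{Hall} used it to study their large-$N$ limits. Convergence of traces was established by Dahlqvist and Norris \cite{DN} on the sphere, by Dahlqvist and Lemoine \cite{DL2} on the torus, and by Dahlqvist \cite{Dahlqvist} in higher genus, following Magee's work \cite{Magee} at zero area. Of these results, we use only Theorem \ref{t.DN}.

Strong convergence originates with Haagerup and Thorbj{\o}rnsen \cite{HT}. It is known for Haar unitaries \cite{CM}, and for Brownian motion on $\U_N$ \cite{CDK} and on the general linear group \cite{BCC}. To our knowledge it was not known for the Brownian loop, or for the full holonomy field of any closed surface of positive area. Liechty and Wang \cite{LW} made a detailed study of the eigenvalue process of the loop, and we use their theorem on its winding number. Norms of polynomials involving several times depend on the eigenvectors as well.

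Several ingredients have precedents. Lemma \ref{l.faithful} is a gauge-invariant uniqueness theorem of the kind proved by Pimsner \cite{Pimsner} and Katsura \cite{Katsura}; see \cite{Hasegawa} for the connection with Bass--Serre trees. Gao and Kunnawalkam Elayavalli \cite{GKE} used such theorems to show that reduced amalgamated products and HNN extensions preserve strong convergence. Their approximating algebras are themselves amalgamated products or HNN extensions, whereas here that structure has to be extracted from a given matrix model. Twists along a curve were used for strong convergence of surface groups in \cite{LouderMagee}, and stability of free diffusions in \cite{GS}. Conditioning on eigenvalue paths to obtain fast mixing of eigenvectors is the idea of \cite{BY}. The Burgers equation of Section \ref{s.shape} goes back to \cite{GM}, and the comparison with the plane in Section \ref{s.genus} is close to \cite{DL1}.

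We do not treat the projective plane or zero area, and we obtain no rate of convergence.

\section{Brownian Bridges on $\U_N$}

This section collects three estimates that are uniform in $N$, and then recalls the eigenvector flow.

\subsection{The Harnack Inequality}

The group $\U_N$ has nonnegative sectional curvature and parallel Ricci tensor. Hamilton's matrix Harnack inequality \cite{Hamilton} for such compact manifolds gives
\begin{equation}\label{e.Harnack}
\frac{d^2}{dr^2}\log\rho_s(Ue^{rX})\ge-\frac1s\|X\|^2_{\mathfrak u_N},\qquad U\in\U_N,\ X\in\mathfrak u_N.
\end{equation}
For $U=O\diag(e^{i\theta_j})O^{-1}$, set
\[ \xi^s_j=\frac1N\del_{\theta_j}\log\rho_s(U),\qquad \xi^s(U)=O\diag(\xi^s_j)O^{-1}. \]
The gradient of $\log\rho_s$ at $U$ is $iU\xi^s(U)$.

\begin{lemma}\label{l.Harnack}
We have $|\xi^s_j|\le2\pi/s$. For any real representatives of the angles, $\theta_j\ge\theta_l$ implies $\xi^s_j-\xi^s_l\ge-(\theta_j-\theta_l)/s$.
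\end{lemma}

\begin{proof}
As a function of $\theta_j$, $\xi_j^s$ is periodic with mean zero, and its derivative is at least $-1/s$ by (\ref{e.Harnack}). This gives the first bound. The function $\frac1N\log\rho_s+\frac1{2s}\sum\theta_j^2$ is convex and symmetric on $\R^N$, so its partial derivatives are ordered as the coordinates are.
\end{proof}

\subsection{Norm Estimates}

Let $W$ be standard Brownian motion in $\mathfrak u_N$.

\begin{definition}\label{d.block}
Let $p_1(r),\dots,p_m(r)$ be deterministic projections with sum $I$, continuous in $r$, of ranks $k_b\ge N/2m$. An {\bf $m$-block Brownian motion} is the solution of
\[ dV=V\circ dM=V\,dM-\tfrac12V\,dr,\qquad V_0=I,\qquad dM=\sum_b\sqrt{N/k_b}\;p_b\,dW\,p_b. \]
\end{definition}

For $m=1$ this is Brownian motion on $\U_N$. The magic formula $dW\,Y\,dW=-\tr(Y)\,dr$ of \cite{DHK} gives
\begin{equation}\label{e.eta}
dM\,Y\,dM=-\eta_r(Y)\,dr,\qquad \eta_r(Y)=\sum_b\frac{\Tr(p_b(r)Y)}{k_b}\,p_b(r).
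\end{equation}

\begin{lemma}\label{l.BG}
There is a universal constant $C$ such that, for $N\ge2$ and predictable $F$,
\[ \Big(\E\sup_{r\le t}\Big\|\int_0^rF\,dM\Big\|^N\Big)^{2/N}\le Cm\int_0^t\big(\E\|F_r\|^N\big)^{2/N}dr. \]
\end{lemma}

\begin{proof}
For unit vectors $x,y$, the martingale $\langle x,\int F\,dM\,y\rangle$ has quadratic variation at most $\frac{2m}N\int\|F\|^2$. The constant in the Burkholder--Davis--Gundy inequality in $L^N$ is $O(\sqrt N)$. A matrix norm is at most twice the maximum of such entries over a $\frac14$-net, which involves at most $9^{4N}$ pairs. Summing $N$th moments and applying Minkowski's inequality proves the claim.
\end{proof}

\begin{lemma}\label{l.cont}
Given $T,\eps>0$, there is $\delta>0$ such that a Brownian motion or bridge of duration $T$ satisfies $\sup_{|t-t'|\le\delta}\|U_t-U_{t'}\|\le\eps$ with high probability, uniformly in its endpoints.
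\end{lemma}

\begin{proof}
For Brownian motion $B$, Lemma \ref{l.BG} gives $\P(\sup_{t\le\delta}\|B_t-I\|>C\sqrt\delta)\le2^{-N}$ when $\delta\le1$. Apply this to finitely many increments. A bridge to $Z$ solves
\[ dU=U\circ dW+iU\xi^{T-t}(Z^{-1}U)\,dt. \]
If $dB=B\circ dW$, then $UB^{-1}$ has derivative of norm at most $2\pi/(T-t)$ by Lemma \ref{l.Harnack}. This handles $[0,2T/3]$, and time reversal handles $[T/3,T]$.
\end{proof}

\subsection{The Eigenvector Flow}\label{s.flow}

Write $U=O\Lambda O^{-1}$ with $\Lambda=\diag(\lambda_j)$ and $\lambda_j=e^{i\theta_j}$. The metric is
\[ N\sum_j d\theta_j^2+N\sum_{j\ne l}|\lambda_j-\lambda_l|^2\,|(O^{-1}dO)_{jl}|^2. \]
This yields the classical skew product decomposition of Brownian motion; cf.\ \cite{Dyson,BY}. The angles solve
\begin{equation}\label{e.Dyson}
d\theta_j=\frac{dw_j}{\sqrt N}+\frac1{2N}\sum_{l\ne j}\cot\frac{\theta_j-\theta_l}2\,dr,
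\end{equation}
with independent standard Brownian motions $w_j$. They form a Doob transform of independent Brownian motions killed on leaving $\{\theta_1<\dots<\theta_N<\theta_1+2\pi\}$. Given the whole path of $\Lambda$,
\begin{equation}\label{e.flow}
dO=O\circ d\Omega,\qquad d\langle\Omega_{jl},\overline{\Omega_{jl}}\rangle=\frac{dr}{N|\lambda_j-\lambda_l|^2}\quad(j\ne l),
\end{equation}
where $\Omega$ is a skew-Hermitian Gaussian martingale with independent circular entries above the diagonal. Independent diagonal entries of any variance may be included, since they only change the phases of the eigenvectors.

\begin{lemma}\label{l.flow}
A gluing datum can be realized with $U_r=O_r\Lambda_rO_r^{-1}$, $C_-=O'\Lambda_hO'^{-1}$ and $A=O_hO'^{-1}$, in such a way that $O$ solves (\ref{e.flow}) conditionally on $(X_\pm,\Lambda,O_0,O')$.
\end{lemma}

\begin{proof}
Fix $C_+$. Run an unconditioned Brownian motion $O_r\Lambda_rO_r^{-1}$ from $C_+$, and let $O'$ be an independent Haar unitary. Then $A=O_hO'^{-1}$ is Haar distributed and independent of the path. Put $C=A^{-1}U_hA=O'\Lambda_hO'^{-1}$. The pair $(A,C)$ has density $\rho_h(C_+^{-1}ACA^{-1})$, and given this pair, $U$ is a bridge. Thus conditioning on $C=C_-$ produces the datum, for almost every $C_-$. Since $C$ is a function of $(\Lambda,O')$, this conditioning does not affect (\ref{e.flow}).
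\end{proof}

\section{Gluing}

We first give an algebraic criterion for a trace to be faithful. We then build a Fock space model for block Brownian motion, and verify the criterion in that model.

\subsection{A Criterion for Faithfulness}

Let $\A$ be a unital $C^*$-algebra with a faithful trace $\tau$. To treat both cases at once, let $1_+,1_-$ be central projections of $\A$ that either both equal $1$ or have sum $1$. Let $c_\pm$ be unitaries of $1_\pm\A$, with trace-preserving expectations $E_\pm\colon1_\pm\A\to C^*(c_\pm)$, extended by zero to $\A$.

\begin{lemma}\label{l.faithful}
Suppose that a $C^*$-algebra contains $\A$ unitally, and contains an element $a$ and projections $Q_\pm\le1_\pm$ such that
\begin{gather}
a^*a=1_-,\qquad aa^*=1_+,\qquad ac_-a^*=c_+,\qquad a(1-Q_-)a^*=Q_+,\label{e.R1}\\
Q_\pm yQ_\pm=E_\pm(y)Q_\pm,\qquad Q_+yQ_-=0\qquad(y\in\A).\label{e.R2}
\end{gather}
Let $\omega$ be a state extending $\tau$, tracial on $\B=C^*(\A,a)$, with $\omega(y^*Q_\pm y)=0$ for $y\in\A$. Then $\omega$ vanishes on the reduced words (\ref{e.reduced}) and is faithful on $\B$.
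\end{lemma}

\begin{proof}
Let $\mathcal T$ be the universal $C^*$-algebra generated by $\A,a,Q_\pm$ with these relations. Pull $\omega$ back to $\mathcal T$, and let $\zeta$ be its GNS vector. By (\ref{e.R2}), $Q_\epsilon$ commutes with $c_\epsilon$. Put $S_\epsilon=Q_\epsilon a_\epsilon=a_\epsilon(1-Q_{-\epsilon})$. Then
\[ a_\epsilon=S_\epsilon+S_{-\epsilon}^*,\qquad S_\epsilon S_\epsilon^*=Q_\epsilon,\qquad S_\epsilon^*yS_{\epsilon'}=\delta_{\epsilon\epsilon'}\,a_\epsilon^*E_\epsilon(y)a_\epsilon(1-Q_{-\epsilon}), \]
and $S_\epsilon^*\A\zeta=0$. Hence a reduced word $w$ satisfies $w\zeta=y_0S_{\epsilon_1}y_1\cdots S_{\epsilon_k}y_k\zeta$. This vector is orthogonal to $\zeta$, and by (\ref{e.R2}) its image under $Q_\pm$ lies in $\B\zeta$. Reduced words and $\A$ span a dense subspace of $\B$, so $\B\zeta$ is dense in the GNS space of $\mathcal T$. A trace with a faithful GNS representation is faithful. It therefore suffices to show that the kernel $\mathcal I$ of the GNS representation of $\mathcal T$ is zero.

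In what follows, products of subspaces denote closed linear spans. Define
\[ \mathcal J_0=\A Q_+\A+\A Q_-\A,\qquad \mathcal F_0=\A+\mathcal J_0,\qquad \mathcal X=\mathcal F_0\{S_+,S_-\}\mathcal F_0, \]
and, for $k\ge1$, $\mathcal J_k=\mathcal X\mathcal F_{k-1}\mathcal X^*$ and $\mathcal F_k=\A+\mathcal J_k$. We have $\mathcal X^*\mathcal X\subset\mathcal F_0$ and $\mathcal J_0\subset\mathcal J_1$. It follows that the $\mathcal F_k$ are increasing $C^*$-algebras, that $\mathcal J_k$ is an ideal of $\mathcal F_k$, and that $\mathcal X^*\mathcal F_k\mathcal X\subset\mathcal F_{k-1}$.

For $|z|=1$, the substitution $a\mapsto(zQ_++\bar z(1-Q_+))a$ preserves the relations. It defines a circle action that fixes $\mathcal F_0$ and multiplies $S_\pm$ by $z$. The spaces $\mathcal X^k\mathcal F_0\mathcal X^{*l}$ span a dense subspace of $\mathcal T$. So the fixed point algebra is $\overline{\bigcup_k\mathcal F_k}$, and $\omega$ is invariant because $\mathcal X^*\zeta=0$. Thus $\mathcal I$ is invariant. If $\mathcal I\ne0$, averaging a positive element shows that $\mathcal I$ meets the fixed point algebra nontrivially, and hence meets some $\mathcal F_k$ nontrivially.

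Let $x=y+j\in\mathcal I$, with $y\in\A$ and $j\in\mathcal J_k$. Since $j\zeta=0$, we get $y\zeta=0$, so $y=0$. Suppose $k=0$. Each $Q_\epsilon y_1xy_2Q_{\epsilon'}$, with $y_1,y_2\in\A$, lies in $\mathcal I$ and has the form $\delta_{\epsilon\epsilon'}dQ_\epsilon$, with $d\in C^*(c_\epsilon)$. As $\|dQ_\epsilon a_\epsilon\zeta\|^2=\tau(a_\epsilon^*d^*da_\epsilon)$, it is zero. Hence $\mathcal J_0x\mathcal J_0=0$ and $x=0$. If $k\ge1$, then by induction $\mathcal X^*x\mathcal X\subset\mathcal I\cap\mathcal F_{k-1}=0$. So $\mathcal J_kx\mathcal J_k=0$, and again $x=0$.
\end{proof}

\subsection{A Free Model for Block Brownian Motion}

Let $V$ be an $m$-block Brownian motion on $[0,2\kappa]$. Fix an integer $n\ge\kappa$ and put $\delta=\kappa/n$. For $1\le j\le2n$, define the independent Hermitian Gaussian matrices
\[ \Gamma_j=-i(M_{j\delta}-M_{(j-1)\delta})=\sqrt\delta\sum_\nu g_{j\nu}\,T_{j\nu}, \]
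where the $g_{j\nu}$ are standard real Gaussians and the $T_{j\nu}$ are deterministic and Hermitian. Let $\ell_{j\nu}$ be the creation operators of an orthonormal family on a full Fock space, and set $L_j=\sum_\nu T_{j\nu}\otimes\ell_{j\nu}$. By (\ref{e.eta}),
\begin{equation}\label{e.L}
L_j^*YL_l=\delta_{jl}\,\bar\eta_j(Y),\qquad \bar\eta_j=\frac1\delta\int_{(j-1)\delta}^{j\delta}\eta_r\,dr,\qquad Y\in\M_N.
\end{equation}
Let $\omega_N$ be the product of $\tr$ and the vacuum state. Put $s_j=\sqrt\delta(L_j+L_j^*)$, and define the ordered products
\[ v_1=\prod_{j\le n}\Big(1+is_j-\frac\delta2\Big),\qquad v_2=\prod_{j>n}\Big(1+is_j-\frac\delta2\Big). \]

\begin{lemma}\label{l.free}
We have $\|v_i^*v_i-1\|+\|v_iv_i^*-1\|\le C_\kappa n^{-1/2}$. For each $*$-polynomial $P$ there is $C=C(P,\kappa)$, independent of $m$ and $n$, with the following property. For fixed $m,n$, and uniformly in the projections and in deterministic tuples $Z$ of contractions, with high probability
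\[ \|P(Z,V_{2\kappa})\|\le\|P(Z,v_1v_2)\|+\frac C{\sqrt n},\qquad |\tr P(Z,V_{2\kappa})-\omega_N(P(Z,v_1v_2))|\le\frac C{\sqrt n}. \]
\end{lemma}

\begin{proof}
It suffices to consider an arbitrary sequence of tuples and projections. We first claim that, for each $*$-polynomial $F$,
\begin{equation}\label{e.Gauss}
\|F(Z,\Gamma)\|\le\|F(Z,s)\|+o(1),\qquad \tr F(Z,\Gamma)=\omega_N(F(Z,s))+o(1).
\end{equation}
We use \cite[Theorem 2.1]{BBvH}. It states that, with probability at least $1-e^{-u^2}$, the spectrum of a Hermitian $d\times d$ Gaussian matrix $Y$ lies within
\[ C\big(\sqrt{\mathsf v\mathsf s}\,(\log d)^{3/4}+\mathsf vu\big) \]
of the spectrum of the operator obtained by replacing its Gaussian coefficients with free semicirculars. Here $\mathsf v^2$ is the norm of the covariance matrix of the entries and $\mathsf s^2=\|\E(Y-\E Y)^2\|$; the mean is arbitrary. For a fixed Hermitian pencil in $\Re Z,\Im Z,\Gamma$, we have $\mathsf s=O(1)$ and $\mathsf v=O(N^{-1/2})$. So almost surely, for all pencils with rational coefficients, the spectrum is contained in that of the free model, when both are computed in algebras of bounded sequences modulo null sequences. By the linearization theorem \cite[Section 2]{HT}, such inclusions yield a $*$-homomorphism $(Z,s)\mapsto(Z,\Gamma)$. This proves the norm bound in (\ref{e.Gauss}).

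For a monomial $F$, Gaussian integration by parts gives
\[ \E[\Gamma_jF]=\delta\sum_{F=F_1\Gamma_jF_2}\E[\bar\eta_j(F_1)F_2]. \]
By the Gaussian Poincar\'e inequality, $\Tr(p_b(r)F_1)/k_b$ has variance $O(N^{-2})$. We may therefore replace $F_1$ by $\E F_1$, with an error $o(1)$ in norm. The resulting recursion is the one satisfied by the $\M_N$-valued vacuum expectation of the free model. Induction on the degree, and the same variance bound for $\tr F$, complete the proof of (\ref{e.Gauss}).

Now let $V^{(n)}=\prod_{j\le2n}(1+i\Gamma_j-\delta/2)$, the Euler scheme for $V_{2\kappa}$. The usual Gronwall proof of convergence of this scheme applies in the norm $(\E\|\cdot\|^N)^{1/N}$, by Lemma \ref{l.BG}. With Markov's inequality, it gives
\begin{equation}\label{e.Euler} \|V_{2\kappa}-V^{(n)}\|\le C_{m,\kappa}n^{-1/2}\quad\text{with high probability.} \end{equation}
It remains to remove the dependence on $m$. The $L_j$ are isometries with orthogonal ranges that do not fill the space. They generate a Cuntz--Toeplitz algebra, so a polynomial in the $s_j$ alone has the same norm as in a scalar free semicircular family. By Voiculescu's asymptotic freeness theorem, that norm is at most the asymptotic norm of the matrix polynomial in the case $m=1$. Applying (\ref{e.Euler}) with $m=1$ on each half interval gives the first assertion. In the same way, the free model of $V^{(n)}-V^{(nn')}$ has norm at most $2C_{1,\kappa}n^{-1/2}$. Use (\ref{e.Gauss}) for this difference and (\ref{e.Euler}) for $V^{(nn')}$, with $n'$ large. Then (\ref{e.Euler}) holds with constant $3C_{1,\kappa}$, and the lemma follows from (\ref{e.Gauss}).
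\end{proof}

\subsection{Proof of Theorem \ref{t.glue}}\label{proof.glue}

By (G1) and (G2), $c_+$ and $c_-$ have the same law. By (G4), $\tau(P(x_\pm)g(c_\pm))=\tau((f_\pm g)(c_\pm))$ for all continuous $g$. So the trace-preserving expectation $E_\pm$ sends $P(x_\pm)$ to $f_\pm(c_\pm)$, and maps $\A_\pm$ into $C^*(c_\pm)$.

\medskip\noindent{\em Step 1: splitting the flow.} Fix $\kappa$ and $n$, and use the realization of Lemma \ref{l.flow}. Apply (G3) with $L=4\kappa/h$, choosing the blocks as a function of $\Lambda$; we discard the event that they do not exist. Let $p_b$ be the coordinate projections of the blocks, and $k_b$ their ranks. Within block $b$,
\[ \frac1{N|\lambda_j-\lambda_l|^2}\ge\frac{4\kappa m}{hN}\ge\frac{2\kappa}{hk_b}. \]
Rescale time from $[0,h]$ to $[0,2\kappa]$. We may then write $\Omega=M^0+\Omega'$, where $M^0$ is a direct sum of independent standard Brownian motions in the $\mathfrak u_{k_b}$, and $\Omega'$ is an independent Gaussian martingale carrying the remaining variance. Define
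\[ d\hat O=\hat O\circ d\Omega',\quad\hat O_0=O_0,\qquad V=O\hat O^{-1},\qquad \hat U_r=\hat O_r\Lambda_r\hat O_r^{-1},\qquad J=\hat O_{2\kappa}O'^{-1}. \]
Then $dV=V\circ(\hat O\,dM^0\,\hat O^{-1})$. Given $\mathcal G=(X_\pm,\Lambda,O',\hat O)$, the process $V$ is therefore an $m$-block Brownian motion, with $p_b(r)=\hat O_rp_b\hat O_r^{-1}$. Moreover,
\[ A=V_{2\kappa}J,\qquad U_r=V_r\hat U_rV_r^{-1},\qquad JC_-J^{-1}=\hat U_{2\kappa}. \]

\noindent{\em Step 2: $\hat U$ stays close to $C_+$.} Put $\mathcal P_r(Y)=\E[V_rYV_r^*\mid\mathcal G]$. By (\ref{e.eta}), $\dot{\mathcal P}_r=\mathcal P_r\circ(\eta_r-\mathrm{id})$. So $\mathcal P_r-e^{-r}\mathrm{id}$ is completely positive, of norm $1-e^{-r}$. For a unit vector $x$, this gives
\[ 1-\Re\langle C_+x,\mathcal P_r(\hat U_r)x\rangle\ge e^{-r}\big(1-\Re\langle C_+x,\hat U_rx\rangle\big)=\tfrac12e^{-r}\|(\hat U_r-C_+)x\|^2. \]
Since $\mathcal P_r(\hat U_r)=\E[U_r\mid\mathcal G]$, we obtain
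\[ \sup_r\|\hat U_r-C_+\|^2\le2e^{2\kappa}\,\E\big[\sup_r\|U_r-C_+\|\bigm|\mathcal G\big], \]
which is negligible by (G2). The blocks have diameter at most $\sqrt{h/4\kappa}$. Hence, for continuous $f$, the matrices $\eta_r(f(C_+))$ and $\eta_r(Jf(C_-)J^{-1})$ differ negligibly from $f(C_+)$, uniformly in $r$.

\medskip\noindent{\em Step 3: the covariance.} Condition on $(X_\pm,\Lambda,O_0,O')$, and put
\[ Y=O_0^{-1}\big(P(X_+)-f_+(C_+)\big)O_0,\qquad \Pi=O_0^{-1}p_b(r)O_0. \]
The law of $\Omega'$, and hence that of $\Pi$, is invariant under conjugation by diagonal unitaries. So the off-diagonal entries of $\Pi$ are orthogonal in $L^2$, and
\[ \E\Big|\frac1{k_b}\sum_{j\ne l}\Pi_{jl}Y_{lj}\Big|^2\le\frac{N\|Y\|^2}{k_b^2}\to0. \]
The diagonal entries of $\Pi$ lie in $[0,1]$ and sum to $k_b$. Their contribution to $\Tr(\Pi Y)/k_b$ is at most $\max|e_j|+\frac{2m}N\sum|e_j'|$ in modulus. The same argument applies to $O'^{-1}(P(X_-)-f_-(C_-))O'$ and $\hat O_{2\kappa}^{-1}p_b(r)\hat O_{2\kappa}$. Together with Step 2, this shows that
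\begin{equation}\label{e.cov}
\|\bar\eta_j(P(X_+))-f_+(C_+)\|\quad\text{and}\quad\|\bar\eta_j(JP(X_-)J^{-1})-f_-(C_+)\|
\end{equation}
are negligible. So is $\|[C_+,L_j]\|$, whose square is at most $2\|\bar\eta_j(C_+)-C_+\|$ by (\ref{e.L}).

Let $R_1=\sum_{j\le n}L_jL_j^*$ and $R_2=\sum_{j>n}L_jL_j^*$. By (\ref{e.L}) these are projections, and
\begin{equation}\label{e.R}
R_1YR_2=0\quad(Y\in\M_N),\qquad (1-R_i)v_i(1-R_i)=(1-\delta/2)^n(1-R_i).
\end{equation}
For the second identity, expand $v_1$ and use $s_{j_1}\cdots s_{j_k}(1-R_1)=\delta^{k/2}L_{j_1}\cdots L_{j_k}(1-R_1)$ for distinct indices at most $n$; likewise for $v_2$. Note that $(1-\delta/2)^n\le e^{-\kappa/2}$.

\medskip\noindent{\em Step 4: passage to the limit.} Suppose the theorem fails. Then there are a polynomial $P_0$ and $\eps>0$ such that, for arbitrarily small $h$ and infinitely many $N$, the following event has probability at least $\eps$: on the glued tuple, the trace of $P_0$ is at distance at least $\eps$ from its asserted limit, or the norm exceeds its asserted limit by $\eps$.

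For $q=1,2,\dots$, take $\kappa=q$, and then choose $n$ large, $h$ small and $N$ large, in that order. We can choose a sample in this event with the following properties. The errors in Lemma \ref{l.free} for $P_0$ are at most $1/q$. The errors in (G1), Step 2 and (\ref{e.cov}), for the first $q$ polynomials with rational coefficients, and the commutators of $C_+$ with $L_j$, are as small as we please in terms of $n$ and $q$.

Form the $C^*$-ultraproduct of the corresponding Fock space models, with the state $\omega=\lim\omega_N$. By (G1), it contains $\A_\pm$, with their traces. It also contains unitaries $J,v_1,v_2$ and projections $R_1,R_2$. The elements $v_i,R_i$ commute with $c_+=Jc_-J^*$, and $(1-R_i)v_i(1-R_i)=0$. By (\ref{e.cov}),
\[ R_1yR_1=E_+(y)R_1\quad(y\in\A_+),\qquad R_2JyJ^*R_2=JE_-(y)J^*R_2\quad(y\in\A_-). \]
Define
\[ a=v_1v_2J,\qquad Q_+=v_1R_2v_1^*,\qquad Q_-=J^*v_2^*(1-R_2)v_2J. \]
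Then $ac_-a^*=c_+$ and $a(1-Q_-)a^*=Q_+$. Since $R_2\le1-R_1$, we have $Q_+\le R_1$; also $Q_-\le J^*R_2J$. As $Q_\pm$ commutes with $c_\pm$, it follows that $Q_\pm yQ_\pm=E_\pm(y)Q_\pm$ for $y\in\A_\pm$. For any $y$ represented by matrices, (\ref{e.R}) gives $Q_+yQ_-=0$, and $\omega(y^*Q_\pm y)=0$ because $L_j^*$ annihilates the vacuum. Finally, $\omega$ is tracial on the algebra generated by $\A_\pm$ and $a$, because the vacuum state is tracial on semicirculars.

In the nonseparating case, apply Lemma \ref{l.faithful} directly. In the separating case, apply it in $2\times2$ matrices over the ultraproduct, to $\A_+\oplus\A_-$, $a\otimes e_{12}$, $Q_+\otimes e_{11}$ and $Q_-\otimes e_{22}$. We find that $C^*(\A_+,a)$, respectively $C^*(\A_+,a\A_-a^*)$, is the reduced HNN extension, respectively the reduced amalgamated free product, with its canonical trace. By Lemma \ref{l.free}, this contradicts the choice of the samples. \qed

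\section{Surfaces of Nonpositive Euler Characteristic}\label{s.genus}

Here we cut the surface along the curve $B$, and show that the cut surface is contiguous to a family of independent matrices.

In the setting of Definition \ref{d.YM}, let $(H(r))_{r\le t_1}$ be, conditionally, a Brownian bridge from $I$ to $H_1$. For $0<h<t_1$, set
\[ X_\pm=X^h=(B,F,H(t_1-h),H_2,\dots,H_n),\qquad U_r=H(t_1-h+r)H_2\cdots H_nK(F)^{-1}B^\iota, \]
with $C_+=U_0$ and $C_-=B$. Let $\mathbb Q$ be the law under which the entries of $X^h$ are independent, with $B,F_i$ Haar distributed and the others heat kernel distributed at times $t_1-h,t_2,\dots,t_n$. The law of $(X^h,A)$ is
\[ Z_N^{-1}\rho_h(C_+^{-1}AC_-A^{-1})\,d\mathbb Q\,dA, \]
so this is a nonseparating gluing datum.

\begin{lemma}\label{l.contig}
Fix $h$. If $\mathcal E_N$ are events determined by $X^h$ with $\mathbb Q(\mathcal E_N)\to0$, then $\P(\mathcal E_N)\to0$.
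\end{lemma}

\begin{proof}
Write $\rho_h=\sum_\lambda e^{-hc_\lambda/2}d_\lambda\chi_\lambda$, summed over highest weights, where $d_\lambda$ is the dimension and $c_\lambda=\frac1N\sum_i\lambda_i(\lambda_i+N+1-2i)$. Schur orthogonality gives $Z_N=\sum e^{-Tc_\lambda/2}d_\lambda^{\,\chi}$. In the nonorientable case this sum runs over the self-dual weights, which for $\U_N$ are all of real type. In either case $Z_N\ge1$. Integrating out $A$ gives
\[ \frac{d\P}{d\mathbb Q}=Z_N^{-1}\sum_\lambda e^{-hc_\lambda/2}\,\overline{\chi_\lambda(C_+)}\chi_\lambda(C_-). \]
Each of $C_\pm$ is Haar distributed under $\mathbb Q$. Hence, for every $L$,
\begin{equation}\label{e.contig}
\P(\mathcal E_N)\le\mathbb Q(\mathcal E_N)^{1/2}\sum_{c_\lambda\le L}e^{-hc_\lambda/2}\|\chi_\lambda\|_{L^4}^2+e^{-hL/4}\sum_\lambda e^{-hc_\lambda/4}.
\end{equation}
Let $m_j=\lambda_j-\lambda_{j+1}$, let $\bar\lambda$ be the mean of the $\lambda_i$, and put $k=\sum_jm_j\min(j,N-j)$. Then
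\[ c_\lambda\ge\bar\lambda^2+\sum_jm_j\frac{j(N-j)}N\ge\bar\lambda^2+\frac k2. \]
Given the $m_j$, the mean $\bar\lambda$ ranges over a translate of $\Z$. So for $s>0$,
\[ \sum_\lambda e^{-sc_\lambda}\le C_s\prod_{j\ge1}(1-e^{-sj/2})^{-2}<\infty, \]
uniformly in $N$. Up to a power of the determinant, the representation $\lambda$ occurs in a tensor product of $k$ factors $\C^N$ or $\overline{\C^N}$. Therefore $\|\chi_\lambda\|_{L^4}^4\le\int|\Tr U|^{4k}dU\le(2k)!$, and $k\le2L$ in the first sum of (\ref{e.contig}). Let $N\to\infty$ and then $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.genus}]\label{proof.genus}
Independent Haar unitaries and unitary Brownian motions converge strongly to their free counterparts \cite{CM,CDK}. By Lemma \ref{l.contig}, $X^h$ has the same strong limit under $\P$. Free unitary Brownian motion is norm-continuous, so (G1) holds with the algebra $\A$ of the theorem. Lemma \ref{l.cont} gives (G2).

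For $r<h$, Lemma \ref{l.contig} with $h-r$ in place of $h$ shows that the spectral measure of $U_r$ tends to the uniform measure. By Lemma \ref{l.cont}, this holds uniformly in $r\in[0,h]$. The eigenvalues keep their cyclic order, so $m$ consecutive blocks of nearly equal size have diameter $O(1/m)$. This proves (G3).

For (G4), let $\A_0$ be generated by the $f_i$ and $h_i$, and let $c$ be either of $c_\pm$. Then $c$ is a Haar unitary free from $\A_0$, and the two generate $\A$. The algebras $c^j\A_0c^{-j}$ are free. Every polynomial is a Laurent polynomial $f(c)$ plus finitely many terms $zc^l$, where $\tau(z)=0$ and $z$ lies in the algebra generated by $c^j\A_0c^{-j}$, $|j|\le L$, for some $L$. The conjugates of $z$ by powers of $c^{2L+1}$ are free and centered. By Voiculescu's inequality for free sums, an average of $k$ of them has norm at most $3\|z\|/\sqrt k$. Conjugation by $C_\pm$ preserves diagonal entries in its own eigenbasis. Thus (G1) yields (G4), with $e_j'=0$.

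Theorem \ref{t.glue} now applies. Since $\|H_1-H(t_1-h)\|$ is negligible and the original tuple does not depend on $h$, that tuple converges strongly.
\end{proof}

\section{The Brownian Loop}

Throughout this section $U$ is the Brownian loop. It solves
\begin{equation}\label{e.loop} dU=U\circ dW+i\xi^{T-t}(U)\,U\,dt. \end{equation}
We show that, for $t<T^\circ$, the drift may be replaced by $\varphi_t(U)$ in operator norm. When $T\ge\pi^2$, we then glue the two hemispheres.

\subsection{The Limit Shape}\label{s.shape}

We identify $\mu_t$ with its density, and write $\Hil\mu(\theta)=\mathrm{p.v.}\int\frac12\cot\frac{\theta-\theta'}2\,\mu(d\theta')$.

\begin{lemma}\label{l.shape}
For $0<t<T^\circ$, the functions $\mu_t$ and $\Hil\mu_t$ are continuous, and in the weak sense
\begin{equation}\label{e.FP} \del_t\mu_t+\del_\theta\big((\Hil\mu_t+\varphi_t)\mu_t\big)=0. \end{equation}
There are $t_*\le T^\circ$ and a continuous concave function $\mathsf e$ on $[0,t_*]$ such that, for $0<t<t_*$, $\mu_t$ has support $[-\mathsf e(t),\mathsf e(t)]$, with $\mathsf e(t)<\pi$. Moreover:
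\begin{itemize}
\item[(1)] if $T\le\pi^2$, then $t_*=T^\circ$;
\item[(2)] if $T\ge\pi^2$, then $\mathsf e(t_*)=\pi$, and $\mu_t$ has full support for $t_*\le t\le T/2$;
\item[(3)] if $T>\pi^2$, then $t_*<T/2$, and $\mu_t$ is bounded below uniformly for $t$ near $T/2$.
\end{itemize}
\end{lemma}

\begin{proof}
If $T\le\pi^2$, then $\mathsf e(t)=2\sqrt{t(T-t)/T}$. The semicircle laws are transported by the velocity field $-\theta/(T-t)+\mathrm{p.v.}\int\mu_t(d\theta')/(\theta-\theta')$, which is (\ref{e.FP}). They are $\frac12$-H\"older, and so is $\Hil\mu_t$ by Privalov's theorem.

Let $T>\pi^2$. The function $(G'(z)-T/2)\sqrt{(z^2-\alpha^2)(z^2-\beta^2)}$ continues across $\R$ by reflection. Its singularities at $\pm\alpha,\pm\beta$ are removable, since $G$ is bounded. It is even and asymptotic to $-Tz^2/2$, so it equals $-\frac T2(z^2-\gamma^2)$ for some $\gamma$. Since $\Re G(x)-Tx/2$ vanishes at $0$ and $\alpha$, we may take $\gamma\in(0,\alpha)$. So $\sigma'$ does not vanish on $(\alpha,\beta)$, and is negative there. Integration by parts gives
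\begin{equation}\label{e.G'} G'(z)=\int_\alpha^\beta\frac{\mathsf m(dx)}{x^2-z^2},\qquad \mathsf m(dx)=-2x\sigma'(x)\,dx, \end{equation}
where $\mathsf m$ is a probability measure. Thus $\Im G'>0$ in the open first quadrant, and $G'$ is strictly increasing on $[0,\alpha)$. Its mean on that interval is $T/2$, so $t_*:=G'(0)<T/2$.

Fix $0<t<T/2$ and put $\Psi(z)=G(z)-tz$. For $x>0$, $\Re\Psi(x+iy)$ decreases strictly in $y>0$, with limit $-tx$. On the real axis, $\Re\Psi$ vanishes at $0$, is strictly convex on $[0,\alpha]$, is positive on $[\alpha,\beta]$, and decreases to $-\infty$ beyond $\beta$. So the part of the first quadrant where $\Re\Psi>0$ is the region under a graph over an interval $(x_-,x_+)\supset[\alpha,\beta]$. The endpoint $x_-$ is nondecreasing in $t$, and is positive exactly when $t>t_*$. For $t<t_*$, the graph ends at the point $iy_0$ with $G'(iy_0)=t$; we then complete it with the segment from $iy_0$ to $0$.

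This curve and its complex conjugate form a piecewise smooth contour around $[\alpha,\beta]$, on which $\Psi=-i\theta$ is imaginary. By the Cauchy--Riemann equations, $\theta$ increases counterclockwise. It equals $0$ at $x_+$ and $\pi$ at $x_-+i0$. Hence the contour has a continuous periodic parametrization $z_t(\theta)$, with $z_t(-\theta)=\overline{z_t(\theta)}$.

The function $e^\Psi$ is analytic off $\pm[\alpha,\beta]$. Collapsing the contour onto $[\alpha,\beta]$, and integrating by parts, we get
\[ a_n(t)=\frac1{2\pi in}\oint e^{n\Psi}dz=\frac1{2\pi}\int_{-\pi}^\pi z_t(\theta)e^{-in\theta}d\theta,\qquad n\ne0. \]
The mean of $z_t$ is $\frac i{2\pi}\oint zG'(z)\,dz=\frac12$, by (\ref{e.G'}). Comparing with (\ref{e.an}), and using $\Hil\mu_t=\sum_{n\ge1}(a_n+a_{-n})\sin n\theta$, we find
\[ \Re z_t=\pi\mu_t,\qquad \Im z_t=\sum_{n\ge1}(a_n-a_{-n})\sin n\theta=\Hil\mu_t+\varphi_t. \]
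The function $\varphi_t$ is smooth, since $|a_{-n}(t)|\le\beta e^{-n\alpha(T/2-t)}$ for $n\ge1$. So $\mu_t$ and $\Hil\mu_t$ are continuous. Next, $\dot a_n=-\frac1{2\pi i}\oint ze^{n\Psi}dz$ says that $\del_tz_t=\frac i2\del_\theta(z_t^2)$ weakly. The real part of this Burgers equation is (\ref{e.FP}).

The statements about the support and the lower bound follow from $\pi\mu_t=\Re z_t\ge x_-$, using weak continuity at $T/2$ and $\mu_t=\mu_{T-t}$. For $t\le t_*$, the edge is
\[ \mathsf e(t)=\inf_{y>0}\big(ty+iG(iy)\big), \]
because the expression being minimized has increasing derivative $t-G'(iy)$. This function is concave and continuous, and equals $\pi$ at $t_*$.
\end{proof}

\subsection{Absence of Outliers}

Lift the angles continuously to $\theta_1(t)\le\dots\le\theta_N(t)\le\theta_1(t)+2\pi$, with $\theta_j(0)=0$, and let $\bar\theta$ be their mean. The {\bf winding number} is $\frac1{2\pi}\sum_j\theta_j(T)$. Liechty and Wang \cite{LW} proved that it is zero with high probability if $T<\pi^2$, and that it converges to a nondegenerate discrete Gaussian law if $T>\pi^2$.

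\begin{lemma}\label{l.outliers}
Uniformly on compact subsets of $[0,T)$, we have $\bar\theta(t)\to0$, and the empirical measure of the lifted angles tends to $\mu_t$, viewed on $[-\pi,\pi]$. Uniformly on $[0,t_*]$, we have $\max_j|\theta_j(t)|\le\mathsf e(t)+o(1)$.
\end{lemma}

\begin{proof}
Fix $t_1<T$. For Brownian motion on $\U_N$, $N\bar\theta$ is a standard real Brownian motion, independent of $e^{-i\bar\theta}U$. So the process $\bar\theta(t)-\frac t{t_1}\bar\theta(t_1)$, $t\le t_1$, is independent of $U_{t_1}$. It therefore has the same law for the loop, and tends to $0$ uniformly. For a small $t_0>0$, Lemma \ref{l.cont} shows that the lifted angles at time $t_0$ lie in $(-1,1)$ with high probability. Thus $\bar\theta(t_0)\to0$ by symmetry of $\mu_{t_0}$, and hence $\bar\theta\to0$ on $[0,t_1]$.

On the circle, the spectral measures converge uniformly in $t$, by Theorem \ref{t.DN} and Lemma \ref{l.cont}. The lifted configuration is obtained from the one in $(-\pi,\pi]$ by a cyclic shift through some number $k$ of places, which changes the mean by $2\pi k/N$. Both means tend to zero, so $k=o(N)$. This proves the first assertion.

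Let $\ell$ be an affine function with $\ell>\mathsf e$ on $[0,t_*]$. Since $\mathsf e$ is concave and continuous, it suffices by symmetry to show that $\theta_N\le\ell+2\eps$ on $[0,t_*]$ with high probability, for each such $\ell$ and each $\eps>0$. Near $t=0$ we have $\theta_N<\ell$, by Lemma \ref{l.cont}. If $T<\pi^2$, the same holds near $t_*=T$, because the winding number is zero. If $T\ge\pi^2$, then $\theta_N(t_*)\le\theta_1(t_*)+2\pi\le\pi+o(1)<\ell(t_*)$, because $\mu_{t_*}$ has full support. We may thus work on an interval $[t',t'']\subset(0,T)$ at whose ends $\theta_N<\ell$ with high probability.

Let $k=\lfloor cN\rfloor$, with $c>0$ small. By the first assertion, $\theta_{N-k}<\ell$ on $[t',t'']$ with high probability. Condition on all endpoints and on the lowest $N-k$ paths. By Section \ref{s.flow}, the top $k$ paths are Brownian bridges with variance parameter $1/N$, conditioned to avoid each other, the floor $\theta_{N-k}$, and the ceiling $\theta_1+2\pi$. Such ensembles are stochastically increasing in their endpoints, floor and ceiling, by the monotone coupling of \cite[Lemmas 2.6 and 2.7]{CH}. Remove the ceiling, raise the floor to $\ell$, and raise all endpoints to $\ell+\eps$, as a limit of distinct endpoints.

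Without the floor, the new paths are $\ell+\eps$ plus the eigenvalues of a $k\times k$ Hermitian Brownian bridge with variance parameter $1/N$. Its norm is uniformly at most $C\sqrt{c}<\eps$ with high probability, by Lemma \ref{l.BG} in dimension $k$. Conditioning on the floor thus changes probabilities by $o(1)$, and $\theta_N\le\ell+2\eps$ follows.
\end{proof}

\subsection{Convergence of the Drift}

\begin{lemma}\label{l.equi}
Let $t_N\to t$, where $0<t<T^\circ$, or $T=\pi^2$ and $t=T/2$. Evaluate all quantities at $U_{t_N}$. For $s=t_N$ and for $s=T-t_N$,
\[ |\xi^s_j-\xi^s_l|\le C|\lambda_j-\lambda_l|+2|\Hil\mu_t(\theta_j)-\Hil\mu_t(\theta_l)|+o(1), \]
uniformly in $j,l$, where $C$ depends only on $t$ and $T$.
\end{lemma}

\begin{proof}
Put $\Phi_j=\xi^{t_N}_j+\xi^{T-t_N}_j$. Both summands satisfy the one-sided bound of Lemma \ref{l.Harnack}, so each increment is controlled by that of the sum. It therefore suffices to prove that
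\begin{equation}\label{e.Phi} \max_j|\Phi_j+2\Hil\mu_t(\theta_j)|\to0. \end{equation}
The angles have density proportional to $\rho_{t_N}\rho_{T-t_N}\prod_{j<l}|\lambda_j-\lambda_l|^2$. For smooth real periodic $f$, the divergence of $\mathcal V=\sum f(\theta_j)\del_{\theta_j}$ with respect to this density is $N^2S$, where
\[ S=\frac1N\sum_jf(\theta_j)\Phi_j+\frac1{2N^2}\sum_{j,l}(f(\theta_j)-f(\theta_l))\cot\frac{\theta_j-\theta_l}2, \]
and the diagonal terms are defined by continuity. Thus $N^2\E S^2=-\E[\mathcal VS]$. In $\mathcal VS$, the Hessian term is bounded below by (\ref{e.Harnack}), and the other terms are bounded by Lemma \ref{l.Harnack}. Hence $S\to0$, which means that
\[ \frac1N\sum_jf(\theta_j)\Phi_j\to-2\int f\,\Hil\mu_t\,d\mu_t. \]
By Lemma \ref{l.Harnack}, $\Phi_j$ is at least any average of $\Phi$ over angles within distance $\eps$ to the left of $\theta_j$, up to an error $O(\eps)$. Likewise it is at most such an average on the right, up to $O(\eps)$. Since $\Hil\mu_t$ is continuous, (\ref{e.Phi}) follows when $\mu_t$ has full support.

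Otherwise $t<t_*$, and by Lemma \ref{l.outliers} all angles are within $o(1)$ of $[-\mathsf e,\mathsf e]$, where $\mathsf e=\mathsf e(t)$. The comparison gives (\ref{e.Phi}) away from the edges, and it gives the lower bound on $\Phi_j$ near $\mathsf e$. For the upper bound there, it suffices by Lemma \ref{l.Harnack} to treat the largest angle. For this step, order the angles in $(-\pi,\pi)$. Let $0\le g\le1$ be smooth, equal to $1$ near $\mathsf e$, and zero near $\pi$. Integrating by parts in $\theta_N\in(\theta_{N-1},\pi)$ gives
\[ \E\Big[g(\theta_N)\Big(\Phi_N+\frac1N\sum_{l<N}\cot\frac{\theta_N-\theta_l}2\Big)\Big]=O(1/N). \]
On the support of $g$, both terms in parentheses are bounded below. The first is at least $-2\Hil\mu_t(\mathsf e)-o(1)$. The second is at least $2\Hil\mu_t(\mathsf e)-o(1)$, as we see by truncating its positive singularity. Since their sum has asymptotic mean zero, $\Phi_N\to-2\Hil\mu_t(\mathsf e)$. The left edge is symmetric.
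\end{proof}

\begin{proposition}\label{p.disc}
The process $(U_t)_{t\le T^\circ}$ converges strongly to a norm-continuous process, given by (\ref{e.ODE}) for $t<T^\circ$.
\end{proposition}

\begin{proof}
By Lemma \ref{l.cont}, it suffices to work on $[0,t_1]$ with $t_1<T^\circ$. If $T\le\pi^2$, multiply $\varphi_t$ by a smooth even cutoff that vanishes near $\pi$ and equals $1$ near the supports of all $\mu_t$, $t\le t_1$. In all cases $\varphi_t$ is then continuous in $t$, with $\sup_t\sum_k|k||\hat\varphi_t(k)|<\infty$. So it is uniformly Lipschitz on unitaries in operator norm.

Let $D_t=\xi^{T-t}(U_t)-\varphi_t(U_t)$, with uniformly bounded eigenvalues $d_j(t)$. We claim that
\begin{equation}\label{e.D} \sup_{t\le t_1}\Big\|\int_0^tD_r\,dr\Big\|\to0. \end{equation}
The angles solve (\ref{e.Dyson}) with the additional drift $\varphi_t(\theta_j)+d_j$. Apply It\^o's formula to $\frac1N\sum f(\theta_j)$, for $f$ smooth and periodic, and subtract (\ref{e.FP}). For $g=f'$ and every subinterval $I$, this gives
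\begin{equation}\label{e.weak} \int_I\frac1N\sum_jg(\theta_j(r))\,d_j(r)\,dr\to0. \end{equation}
The same holds for $g=1$, because $\bar\theta\to0$ and $\varphi_t$ is odd. So (\ref{e.weak}) holds for all continuous periodic $g$.

Define the continuous kernel
\[ K_r^\eps(\theta,\theta')=\frac{e^{\cos(\theta-\theta')/\eps}}{\int e^{\cos(\theta-\theta'')/\eps}\,\mu_r(d\theta'')}. \]
Let $D_r^\eps$ have the eigenvectors of $U_r$ and the eigenvalues $\frac1N\sum_lK^\eps_r(\theta_j,\theta_l)d_l$. For each $r>0$, the angles approach the support of $\mu_r$ by Lemma \ref{l.outliers}, and $d_j$ is an asymptotically equicontinuous function of $\lambda_j$ by Lemma \ref{l.equi}. Hence $\limsup_N\E\|D_r-D_r^\eps\|$ tends to $0$ with $\eps$. It is also at most $2\sup|d_j|$. By Fatou's lemma and dominated convergence, it suffices to prove (\ref{e.D}) for $D^\eps$.

Approximate $K^\eps$ uniformly by finite sums of products $g_0(r)g_1(\theta)g(\theta')$. Each product contributes
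\[ \int_0^tg_0(r)g_1(U_r)\,\frac1N\sum_lg(\theta_l)d_l\,dr. \]
By Lemma \ref{l.cont}, the matrix factor is nearly constant in norm on the intervals of a fine deterministic partition. So the contribution tends to zero by (\ref{e.weak}), and (\ref{e.D}) is proved.

Let $dB=B\circ dW$ with $B_0=I$, and put $Y=UB^{-1}$. By (\ref{e.loop}),
\[ \dot Y=i\varphi_t(YB)Y+iD_tY. \]
Since $\dot Y$ is bounded, (\ref{e.D}) and integration by parts give $\sup_t\|\int_0^tD_rY_r\,dr\|\to0$. By Gronwall's inequality, $Y$ is uniformly within $o(1)$ of the solution of (\ref{e.ODE}) with $B$ in place of $b$. Discretizing time and truncating Fourier and exponential series approximates that solution by $*$-polynomials in finitely many values of $B$. The error is controlled by the modulus of continuity of $B$, and the same approximation applies to $b$. Since $B$ converges strongly to $b$ \cite{CDK}, the proposition follows. The cutoff has no effect on the limit equation, because the spectrum of $u_t$ is the support of $\mu_t$.
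\end{proof}

\subsection{Regularity at the Equator}

Assume now that $T\ge\pi^2$. The next proposition supplies (G4).

\begin{proposition}\label{p.diag}
Fix a polynomial $P$ and times $r_i\le T/2$. For $0<t\le T/2$, let $Y_{jl}$ be the entries of $P((U_{r_i\wedge t})_i)$ in an eigenbasis of $U_t$, and let $\E_\Lambda$ denote expectation given the eigenvalues of $U_t$.
\begin{itemize}
\item[(1)] For each fixed $t$, $\frac1N\sum_j|Y_{jj}-\E_\Lambda Y_{jj}|\to0$.
\item[(2)] There is a continuous function $f$ such that $\max_j|\E_\Lambda Y_{jj}-f(\lambda_j)|\to0$ whenever $t=t_N\to T/2$.
\end{itemize}
\end{proposition}

\begin{proof}
Both statements are stable under approximation in norm. By Lemma \ref{l.cont}, we may assume that all $r_i\le s$, with $t-s$ bounded below. We may also assume that the polynomial is a self-adjoint contraction.

Write $U_t=O\Lambda O^{-1}$, with uniformly random phases in $O$. Given $\Lambda$ and $(U_r)_{r\le s}$, the density of $O$ is proportional to $q=\rho_{t-s}(U_s^{-1}O\Lambda O^{-1})$. Fix $j\ne l$, let $X=e_{jl}-e_{lj}$ in matrix units, and let $\del$ be the derivative along $Oe^{\eps X}$. Then
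\[ \del\big((Y_{jj}-Y_{ll})\Re Y_{jl}\big)=(Y_{jj}-Y_{ll})^2-4(\Re Y_{jl})^2. \]
Integration by parts and the Cauchy--Schwarz inequality give
\begin{equation}\label{e.CR}
\E_\Lambda(Y_{jj}-Y_{ll})^2\le4\E_\Lambda|Y_{jl}|^2+2\big(I_{jl}\,\E_\Lambda|Y_{jl}|^2\big)^{1/2},
\end{equation}
where $I_{jl}=\E_\Lambda(\del\log q)^2=-\E_\Lambda\del^2\log q$. With $X'=\Lambda^{-1}X\Lambda$, we have
\begin{gather*}
e^{\eps X}\Lambda e^{-\eps X}=\Lambda\exp\big(\eps(X'-X)-\tfrac{\eps^2}2[X',X]+O(\eps^3)\big),\\
\|X'-X\|_{\mathfrak u_N}^2=2N|\lambda_j-\lambda_l|^2,\qquad [X',X]=2i\sin(\theta_j-\theta_l)(e_{jj}-e_{ll}).
\end{gather*}
Differentiating $\rho_t=\rho_s*\rho_{t-s}$ shows that $\E_\Lambda\del_{\theta_j}\log q=N\xi_j^t$. So (\ref{e.Harnack}) yields $I_{jl}\le CNw_{jl}$, where
\[ w_{jl}=|\lambda_j-\lambda_l|\big(|\lambda_j-\lambda_l|+|\xi_j^t-\xi_l^t|\big)+\frac1N. \]
The right side of (\ref{e.CR}) is thus at most $C(Nw_{jl}\E_\Lambda|Y_{jl}|^2)^{1/2}$. For indices $j,k$, put
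\[ \Xi_{jk}=\frac1N\sum_{l\ne j,k}\frac1{\max(w_{jl},w_{kl})}. \]
Since $\sum_l(|Y_{jl}|^2+|Y_{kl}|^2)\le2$, some $l\ne j,k$ satisfies
\[ N\max(w_{jl},w_{kl})\,\E_\Lambda(|Y_{jl}|^2+|Y_{kl}|^2)\le2/\Xi_{jk}. \]
Comparing both $Y_{jj}$ and $Y_{kk}$ with $Y_{ll}$, we conclude that
\begin{equation}\label{e.modulus} \E_\Lambda(Y_{jj}-Y_{kk})^2\le C\,\Xi_{jk}^{-1/2}. \end{equation}

(1) Lemma \ref{l.Harnack} gives $w_{jl}\le C|\lambda_j-\lambda_l|+1/N$. Restrict $\lambda_j$ to a compact set near which $\mu_t$ is bounded below; such sets carry arbitrarily nearly all the mass. For fixed small $\delta$, with high probability $\Xi_{jk}\ge c\log(1/\delta)$ whenever $|\lambda_j-\lambda_k|\le\delta$. By (\ref{e.modulus}), $Y_{jj}$ is close in mean square to the average $\sum_kg(\lambda_k)Y_{kk}/\sum_kg(\lambda_k)$, where $g$ is a nearby narrow bump from a fixed finite family. These averages converge to constants by Proposition \ref{p.disc}. Hence $Y_{jj}$ is close in mean square to a function of $\Lambda$, which proves (1).

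(2) Here $\Xi_{jk}\ge c\log(1/\delta)$ holds with high probability for {\em all} pairs with $|\lambda_j-\lambda_k|\le\delta$. If $T>\pi^2$, this is because $\mu_{T/2}$ is bounded below. If $T=\pi^2$, then $\Hil\mu_{T/2}$ is $\frac12$-H\"older, so Lemma \ref{l.equi} gives $w_{jl}\le C|\lambda_j-\lambda_l|^{3/2}+o(1)$. Also, $\mu_{T/2}$ gives mass at least $cr^{3/2}$ to every arc of length $r$. Summing over dyadic scales gives the bound.

By (\ref{e.modulus}), $\E_\Lambda Y_{jj}$ is therefore an asymptotically equicontinuous function of $\lambda_j$. For continuous $g$, the average $\frac1N\sum g(\lambda_j)\E_\Lambda Y_{jj}$ tends to $\tau(P((u_{r_i})_i)g(u_{T/2}))$, by Proposition \ref{p.disc} and Lemma \ref{l.cont}. Since $\mu_{T/2}$ has full support, these two facts give uniform convergence to a deterministic continuous function.
\end{proof}

\subsection{Proofs of Theorem \ref{t.sphere} and Corollary \ref{c.topology}}

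\begin{proof}[Proof of Theorem \ref{t.sphere}]\label{proof.sphere}
For $T<\pi^2$ this is Proposition \ref{p.disc}. Let $T\ge\pi^2$, fix a finite set of times containing $T/2$, and let $A$ be a Haar unitary independent of the loop. With $r$ ranging over this set, define
\[ X_+=(U_{r\wedge(T/2-h)})_{r\le T/2},\qquad X_-=(A^{-1}U_rA)_{r\ge T/2}, \]
and put $C_+=U_{T/2-h}$ and $C_-=A^{-1}U_{T/2}A$. The Markov property and the conjugation invariance of $\rho_t$ show that these matrices, together with the path on $[T/2-h,T/2]$, form a separating gluing datum.

Proposition \ref{p.disc}, its time reversal, and Lemma \ref{l.cont} give (G1) and (G2). For (G3), split the ordered lifted angles into $m$ consecutive blocks of nearly equal size. If $T>\pi^2$, they have diameter $O(1/m)$, by Lemma \ref{l.shape}(3). If $T=\pi^2$, Lemma \ref{l.outliers} shows that the angles converge uniformly to semicircle quantiles on $[T/2-h,T/2]$, so the diameter is $O(m^{-2/3})$. In both cases the squared diameter is $o(1/m)$. Proposition \ref{p.diag} and its time reversal give (G4).

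The glued tuple differs negligibly from the loop at the chosen times. Theorem \ref{t.glue} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.topology}]
If $T<\pi^2$, then $-1$ is not in the spectrum of any $u_t$, and $\exp(r\log u_t)$, $0\le r\le1$, contracts the loop.

Let $T>\pi^2$, and suppose that the loop extends to a continuous map from a disc to the invertible elements. On a fine triangulation, replace this map by a piecewise affine one, still invertible. We take its boundary vertices to have values $u_{t_i}$, and its interior vertices to have values that are $*$-polynomials in the $u_t$. Evaluate these polynomials at the Brownian loop. Strong convergence implies convergence of the least singular value at each point of the disc. The convergence is uniform, because the maps are uniformly Lipschitz. So with high probability the polygon through the $U_{t_i}$ is contractible among invertible matrices. By Lemma \ref{l.cont}, for a fine triangulation this polygon is homotopic to the Brownian loop with high probability. The winding number then tends to zero, contrary to \cite{LW}.
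\end{proof}

\end{document}
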